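\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\setenumerate{label=(\alph*)}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\hX}{\widehat X}
\newcommand{\by}{\mathbf y}
\newcommand{\bg}{\mathbf g}
\newcommand{\bo}{\mathbf o}
\newcommand{\sm}{\mathsf{small}}
\newcommand{\md}{\mathsf{moderate}}

\title{Randomized Greedy Online Edge Coloring Has a Sharp Threshold\\ on Randomly-Ordered Graphs}
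\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The randomized greedy algorithm gives each arriving edge a uniformly random legal color from a fixed palette. Dudeja, Goswami and Saks proved that it succeeds with $(1+o(1))\Delta$ colors when the edges of an $n$-vertex graph of maximum degree $\Delta=\omega(\log n)$ arrive in random order. Their bound on the number of colors needed beyond $\Delta$ is $O(\Delta/\sqrt{\log(\Delta/\log n)})$.

We determine this number asymptotically, for all $\Delta=\omega(\log n)$. For each fixed $\delta>0$, with high probability the algorithm succeeds on every simple graph with $\Delta+(1+\delta)\sqrt{\Delta\ln(n\sqrt\Delta)}$ colors, and fails on every $\Delta$-regular simple graph with $\Delta+(1-\delta)\sqrt{\Delta\ln(n\sqrt\Delta)}$ colors.
\end{abstract}

\tableofcontents

\section{Introduction}

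In online edge coloring, the edges of an $n$-vertex simple graph of maximum degree $\Delta$ are presented one by one, and each must at once receive a color that no adjacent edge has. Offline, $\Delta+1$ colors are enough by Vizing's theorem. Online, any greedy rule succeeds with $2\Delta-1$ colors. Bar-Noy, Motwani and Naor \cite{BMN} showed that this is optimal for small $\Delta$. For $\Delta=\omega(\log n)$ they proposed the \emph{randomized greedy algorithm} $\cA$: fix $k$ colors, and give each edge a uniformly random color among those still free at both endpoints. The algorithm \emph{fails} if some edge finds no such color. We call $k-\Delta$ the \emph{surplus}.

Dudeja, Goswami and Saks \cite{DGS} gave the first analysis of $\cA$ beyond trees. Their first main theorem says that in a uniformly random edge order, a surplus of $\epsilon\Delta$ suffices for each constant $\epsilon>0$. Their proof needs $\Delta\ge e^{\Theta(1/\epsilon^2)}\log n$, so the smallest surplus it allows has order $\Delta/\sqrt{\log(\Delta/\log n)}$. On trees, in contrast, $O(\sqrt{\Delta\log n})$ is enough (see \cite[Section 1.1]{DGS}). We show that in random order the bound for trees holds for all graphs, and we find the leading constant.

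\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
Let $\Delta=\omega(\log n)$ and let the edges arrive in uniformly random order. With surplus $(1+o(1))\sqrt{\Delta\ln(n\sqrt\Delta)}$, the algorithm $\cA$ succeeds with high probability on every simple graph of maximum degree $\Delta$. The constant $1$ is optimal for every $\Delta$-regular graph.
\end{theorem}

Thus cliques, complete bipartite graphs and regular graphs of high girth all obey the same formula. For a palette of $(1+\epsilon)\Delta$ colors, the degree requirement drops to $\Delta\ge C\epsilon^{-2}\log n$, which is the right order. Our results concern random order only; we do not address the second theorem of \cite{DGS}, on dense graphs in adversarial order.

\paragraph{Related Work on Online Edge Coloring.}
Bhattacharya, Grandoni and Wajc \cite{BGW} designed a random-order algorithm with surplus $O(\Delta^{a}\log^{1-a}n)$ for a constant $a$ slightly below $1$. For adversarial order, Blikstad, Svensson, Vintan and Wajc obtained surplus $O(\Delta^{3/4}\log^{1/2}\Delta+\Delta^{2/3}\log^{1/3}n)$ with randomization \cite{BSVW24}, and $O(\Delta^{15/16}\log^{1/16}n)$ without it \cite{BSVW25}. The latter paper also achieves surplus $o(\Delta)$ with randomization for $\Delta=\omega(\sqrt{\log n})$. All of these algorithms differ from $\cA$. For $\cA$ itself on general graphs, we know of no published improvement on \cite{DGS}.

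\paragraph{Other Random Greedy Processes.}
Guo, Patton and Warnke \cite{GPW} analyzed the same coloring rule on randomly sampled hyperedges. The process is also a relative of random greedy matching in $3$-uniform hypergraphs. There, the direct differential equation method stops well before the end of the process \cite{BB}. For triangle removal, Bohman, Frieze and Lubetzky \cite{BFL} reached the correct exponent by tracking a large family of subgraph counts, and sharp constants were found recently \cite{OAI,Kee}. We use none of these results. Our process has nonuniform rates, the graph is arbitrary, and we must control every edge even when $n$ is almost exponential in $\Delta$.

\subsection{Our Approach}

The formula comes from a short calculation. In a regular graph, each of the last $n\sqrt\Delta$ edges sees about $k-\Delta$ free colors at each endpoint. Two independent random sets of this size are disjoint with probability about $\exp(-(k-\Delta)^2/k)$. So failures should appear when $(k-\Delta)^2/\Delta$ falls below $\ln(n\sqrt\Delta)$.

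The difficulty is the growth of errors. When a fraction $p$ of the colors is free at each vertex, an edge has about $kp^2$ legal colors. We must follow the process until $kp^2$ is of order $\log n$, so we can afford relative errors that grow like $p^{-1}$. The triangle inequality gives $p^{-3}$.

We therefore track a \emph{forecast} of the future, computed from the current state by message-passing equations that ignore cycles. As the process runs, the forecast for a fixed future time is almost a martingale. Its variance is governed by an $\ell^2$ norm, and in $\ell^2$ errors do grow at most like $p^{-1}$, because the linearized equations are driven by a positive semidefinite matrix. Its drift comes essentially from cycles, and is small enough to survive a much cruder estimate.

This takes us to the time when $kp^2$ is a large constant times $\log n$. Afterwards, large relative errors really occur. We show that they are locally rare, and then justify the calculation above.

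\paragraph{Comparison to Prior Work.}
The forecast equations are an instance of dynamic message passing \cite{KN,LMZ}. Applying the generator of a Markov chain to a deterministic flow is a standard way to bound mean-field errors; see \cite{Ying,AG}. Comparison with a tree model under a stability condition also appears in \cite{Kee}. The idea that few nearly orthogonal martingales can be large simultaneously comes from \cite{DGS}, and related arguments appear in \cite{BSVW25}. The main new ingredient here is the set of estimates in Section~\ref{sec:forecast}, which hold on every graph and lose no logarithmic factors.

\paragraph{Paper Outline.}
Section~\ref{sec:prelim} states the results and defines the forecast. Section~\ref{sec:forecast} bounds the effect of one step on the forecast. Section~\ref{sec:mart} recalls a concentration inequality, which Section~\ref{sec:well} uses to control most of the process. Section~\ref{sec:main} treats the end of the process and proves the theorem. Section~\ref{sec:further} lists two questions.

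\section{Preliminaries}\label{sec:prelim}

\subsection{Online coloring}

Probabilities are over both the edge order and the choices of $\cA$. We write
\[
L=\ln n,\qquad \Lambda=\ln(n\sqrt\Delta).
\]
We always assume $\Delta<n$, so that $L\le\Lambda\le 3L/2$.

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1)$ there are $N,c_\delta>0$ such that the following holds whenever $\Delta\ge N\ln n$. Let $G$ be a simple $n$-vertex graph of maximum degree at most $\Delta$, and run $\cA$ with $k$ colors on a uniformly random ordering of its edges.
\begin{enumerate}
\item If $k\ge\Delta+(1+\delta)\sqrt{\Delta\Lambda}$, then $\cA$ succeeds with probability at least $1-n^{-\delta}$.
\item If $G$ is $\Delta$-regular and $k\le\Delta+(1-\delta)\sqrt{\Delta\Lambda}$, then $\cA$ fails with probability at least $1-n^{-c_\delta}$.
\end{enumerate}
\end{theorem}

The theorem also gives an exponentially small failure probability, as in \cite{DGS}.

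\begin{corollary}
There is an absolute constant $C$ such that, for any $\epsilon>0$, if $\Delta\ge C\epsilon^{-2}\ln n$ and $k\ge(1+\epsilon)\Delta$, then $\cA$ fails in random order with probability at most $\exp(-\epsilon^2\Delta/C)$. In particular, for all $n$ and $\Delta$, surplus $\sqrt{C\Delta\ln n}$ suffices with probability at least $1-1/n$.
\end{corollary}
\begin{proof}
For $\epsilon\ge1$ the algorithm cannot fail. Otherwise, add isolated vertices until there are $\lceil\exp(2\epsilon^2\Delta/C)\rceil$ vertices, and apply Theorem~\ref{thm:main}(a) with $\delta=1/2$.
\end{proof}

Theorem~\ref{thm:main} is trivial unless $\Delta\le k\le2\Delta$, which we assume from now on.

\subsection{The probability space}

Give the edges independent exponential arrival times of mean $1$. An edge is \emph{pending} until it arrives. Let $F(v)$ be the set of colors currently free at $v$. For $e=uv$, let $F(e)=F(u)\cap F(v)$ and $Y_e=|F(e)|$. An edge that arrives with $Y_e=0$ is left uncolored, and the process continues.

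A \emph{slot} is a vertex-color pair $(v,c)$, and it is \emph{live} if $c\in F(v)$. An edge is live if it is pending. Slots and edges are called \emph{elements}; we use $i,j,l$ for slots and $x,y$ for elements. The \emph{state} is the vector $X$ of indicators of the live elements.

A \emph{triple} is a set $\gamma=\{e,(u,c),(v,c)\}$ with $e=uv$. It is live if its three elements are. The process is then a Markov chain in which each live triple \emph{fires} at rate $\lambda_\gamma=\lambda_e=1/Y_e$, killing its three elements. Since $G$ is simple, two elements lie in at most one common triple.

\paragraph{Notation.}
For a pending edge $e=uv$, let $I(e)$ be the set of the $2Y_e$ slots in its live triples, and write $e\sim i$ if $i\in I(e)$. The \emph{partner} of $i=(v,c)$ across $e$ is $i^e=(u,c)$. Let $w$ be the symmetric matrix, indexed by live elements, with $w(x,y)=\lambda_\gamma$ if $x\ne y$ lie in a live triple $\gamma$, and $w(x,y)=0$ otherwise. Its matrix powers are $w^m$. We write $\one_\gamma$ for the indicator vector of $\gamma$, and put $\nu_x^\gamma=(w\one_\gamma)(x)$.

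The ideal probabilities of being live at time $t$ are
\[
p_e(t)=e^{-t},\qquad p_{(v,c)}(t)=p_v(t)=1-(1-e^{-t})\deg(v)/k\ \ge\ e^{-t}.
\]
The ideal death rates are $\theta_x=-\dot p_x/p_x$. Thus $\theta_e=1$ and $\theta_{(v,c)}=\theta_v=\deg(v)e^{-t}/(kp_v)\le1$. The ideal value of $Y_e$ is $\mu_e=kp_up_v$, and we put $\mu_\gamma=\mu_e$ for the triples of $e$. The \emph{load} of an element $x$ is
\[
S_x(X,t)=\sum_{\gamma=\{x,y,y'\}}\frac{X_yX_{y'}}{\mu_\gamma(t)} .
\]
In particular $S_e=Y_e/\mu_e$. Substituting $X=p(t)$ gives $S_x=\theta_x(t)$ for every $x$.

\subsection{The forecast}

Fix a state at time $s$. For $t\ge s$ write $T=t-s$ and $q=e^{-T}$. The objects $F(e)$, $I(e)$, $\lambda$, $w$ refer to the fixed state, and a dot denotes a derivative in $t$.

\begin{definition}[Forecast]
For $e\sim i$, with $i$ of color $c$, define $\phi_{ei}(t)$ by $\phi_{ei}(s)=1$ and
\begin{equation}\label{eq:dmp}
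\dot\phi_{ei}=-q\,g_{ei},\qquad
g_{ei}=\psi_{e,i^e}\int_0^1\prod_{c'\in F(e)\setminus\{c\}}(1-rz_{ec'})\,dr,
\end{equation}
where
\[
\psi_{ej}=\prod_{e'\sim j,\ e'\ne e}\phi_{e'j},\qquad z_{ec}=\psi_{e,(u,c)}\,\psi_{e,(v,c)}\quad(e=uv).
\]
The \emph{forecast} $\hX(t)$ has $\hX_i=\prod_{e\sim i}\phi_{ei}$ for live slots, $\hX_e=q$ for pending edges, and $\hX_x=0$ for dead elements. The forecast load is $U_{x,t}=S_x(\hX(t),t)$.
\end{definition}

Informally, $\phi_{ei}$ is the chance that $e$ has not used $i$, and $\psi_{ei}$ is the chance that no other edge has. Since $0\le g_{ei}\le1$, the solution exists for all $t$ and satisfies $q\le\phi_{ei}\le1$. For a given state, it depends on $s$ and $t$ only through $T$. Because $\sum_cz_c\int_0^1\prod_{c'\neq c}(1-rz_{c'})\,dr=1-\prod_c(1-z_c)$, every vertex $v$ satisfies
\begin{equation}\label{eq:row}
\frac{d}{dt}\sum_c\hX_{(v,c)}=-q\sum_{e\ni v\text{ pending}}\Big(1-\prod_{c\in F(e)}(1-z_{ec})\Big).
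\end{equation}

\subsection{Technical parameters}

Let $C_1$ be a large absolute constant. Let $b\ge100$ be a constant that is large in terms of $C_1$ and $\delta$. Put
\[
\eps=\sqrt{L/k},\qquad d(t)=ke^{-2t},\qquad \rho(t)=C_1\sqrt{L/d(t)},\qquad s_*=\tfrac35\ln(1/\eps).
\]
Note that $\mu_e(t)\ge d(t)$. Define $t_1$ by $d(t_1)=bL$. Then $t_1\le\ln(1/\eps)\le L$, and $\rho(t_1)=C_1/\sqrt b$ is as small as we wish. Also $\int_0^t\rho\le\rho(t)$.

For $s\le t\le t_1$ we abbreviate $D=d(s)$, $d=d(t)=De^{-2T}$ and $\rho=\rho(t)$, and we put
\[
\kappa=\kappa(s)=e^{-3s/4}+\frac{L}{D\sqrt{1+s}},\qquad
\sigma=\frac1{d\,(1+T)},\qquad \beta=\sigma\,(\kappa+d^{-2/3}).
\]
We write $a\lesssim a'$ for $a=O(a')$. Thus $1/D\lesssim\kappa\lesssim1$ and $\sigma^2\le\beta\lesssim\sigma$. All $o(1)$ terms are as $N\to\infty$ with the other constants fixed; in this limit $\eps\to0$ and $L,t_1\to\infty$. In Sections~\ref{sec:forecast} and~\ref{sec:well}, implied constants are absolute. In particular they do not depend on $C_1$ or $b$.

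\section{Properties of the forecast}\label{sec:forecast}

\begin{definition}[Good states]
A state is \emph{good at time $s\le t_1$} if the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item $|U_{x,t}-\theta_x(t)|\le\rho(t)$ for all live $x$ and all $t\in[s,t_1]$.
\item $w^2(x,y)\le C_2\kappa/D$ for all distinct live $x,y$. Here $C_2$ is an absolute constant, fixed in Lemma~\ref{lem:codeg}.
\item If $s\le s_*$, then $w^2(i,j)\le(\theta_v(s)+\eps^{1/11})/|F(v)|$ for all distinct live slots $i,j$ at the same vertex $v$.
\end{enumerate}
\end{definition}

This section is deterministic. We fix a state that is good at time $s$, and let $t\in[s,t_1]$. The letter $\gamma$ ranges over live triples, and $f$ always denotes the edge of $\gamma$. A superscript $\gamma$ on a forecast quantity refers to the state obtained by firing $\gamma$ at time $s$. Our goal is the following bound on the jumps and the drift of $U_{x,t}$.

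\begin{proposition}\label{prop:step}
Let $x$ be live, and write $U=U_{x,t}$.
\begin{enumerate}
\item $|U^\gamma-U|\lesssim\nu_x^\gamma+V^\gamma$, where $\max_\gamma V^\gamma\lesssim1/d$ and $\sum_\gamma\lambda_\gamma(V^\gamma)^2\lesssim\beta$.
\item With $\partial_s$ taken at a fixed state,
\[
\Big|\partial_sU+\sum_\gamma\lambda_\gamma(U^\gamma-U)\Big|\lesssim\sigma+\frac\kappa d\cdot\begin{cases}\ln L&\text{if }s\le s_*,\\ e^T&\text{if }s>s_*.\end{cases}
\]
\end{enumerate}
\end{proposition}

\subsection{Basic estimates}

By (G1) at $t=s$, we have $\lambda_e=(1+O(\rho(s)))/\mu_e(s)$ and
\begin{equation}\label{eq:rate}
\sum_{\gamma\ni x}\lambda_\gamma=\theta_x(s)+O(\rho(s)).
\end{equation}
So $w$ has entries $O(1/D)$ and row sums $O(1)$. With (G2), it follows that for fixed $m\ge2$ all entries of $w^m$ are $O(\kappa/D)$, except for the diagonal entries of $w^2$, which are $O(1/D)$. Hence
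\begin{equation}\label{eq:rows}
\text{for fixed $m\ge2$, every row of $w^m$ has $\ell^2$ norm $O(\sqrt{\kappa/D})$.}
\end{equation}

For a family of numbers $V=(V^\gamma)$, put $\|V\|_\infty=\max_\gamma|V^\gamma|$ and $\|V\|_\lambda^2=\sum_\gamma\lambda_\gamma(V^\gamma)^2$. We call $V$
\begin{align*}
&\text{\emph{moderate} if}&\|V\|_\infty&\lesssim\sigma&&\text{and}&\|V\|_\lambda&\lesssim\sqrt\sigma,\\
&\text{\emph{small} if}&\|V\|_\infty&\lesssim\beta/(1+T)&&\text{and}&\|V\|_\lambda&\lesssim\sqrt\beta.
\end{align*}
In formulas, $\md$ and $\sm$ stand for such families. The following rules are immediate from the definitions and the bounds on $w$.
\begin{enumerate}[label=(R\arabic*)]
\item Small families are moderate. Both classes are preserved by linear combinations whose coefficients are independent of $\gamma$ and have total mass $O(1)$. Both are preserved by integration over $[s,t]$, since the four bounds grow exponentially in $T$.
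\item Fix $m\ge1$ and a polynomial $P$. Then $\sum_\gamma\lambda_\gamma(w^m\one_\gamma)(x)\lesssim1$, and $P(T)(w^m\one_\gamma)(x)$ is moderate. If $m\ge2$, the latter is $\sm+O(\sigma)\one_\gamma(x)$.
\item If $\|V\|_\infty\lesssim L^{1/10}\sigma^2$ and $\|V\|_\lambda\lesssim L^{1/10}d^{-3/2}$, then $V$ is small. This uses $1+T\lesssim L\le d$.
\end{enumerate}

For $e\sim i$ and $j\in I(e)$, define
\[
h_{ei}=-\frac{\dot\phi_{ei}}{\phi_{ei}},\qquad \ell^e_{ij}=\frac{\partial\ln g_{ei}}{\partial\ln\psi_{ej}},\qquad \alpha_i=q\,\frac{p_i(s)}{p_i(t)}.
\]
The function $\alpha_i$ is nonincreasing, starts at $1$, and satisfies $\alpha_i\theta_i(s)=\theta_i(t)$. Clearly $\ell^e_{ii}=0$ and $\ell^e_{i,i^e}=1$. When the pair $(e,i)$ is understood, we use the weights
\[
\omega_i=0,\qquad\omega_{i^e}=1,\qquad\omega_j=\lambda_e\ \text{ for all other }j\in I(e).
\]
For distinct $j,l\in I(e)\setminus\{i\}$, put $\omega_{jl}=\omega_j\omega_l+\lambda_e\one[l=j^e]$. Then $\sum_j\omega_j\le3$ and $\sum_l\omega_{jl}\lesssim\omega_j$.

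\begin{lemma}\label{lem:basic}
For live slots $i$ and edges $e\sim i$,
\[
\hX_i=(1+O(\rho))\frac{p_i(t)}{p_i(s)},\qquad h_{ei}=(1+O(\rho))\alpha_i\lambda_e,\qquad\sum_{e\sim i}h_{ei}=\theta_i(t)+O(\rho).
\]
Also $\ell^e_{ij}=-(1+O(\rho))\lambda_e$ for $j\ne i,i^e$.

Suppose that each $\psi_{ej}$ is multiplied by $1+\chi_j$, where $|\chi_j|\le1/4$, except that one $\chi_j$ may equal $-1$. Then $g_{ei}$ is multiplied by
\begin{equation}\label{eq:taylor}
1+\sum_j\ell^e_{ij}\chi_j+O\Big(\sum_{j\ne l}\omega_{jl}|\chi_j\chi_l|\Big).
\end{equation}
\end{lemma}
\begin{proof}
If numbers $z_c\in[0,1]$ have sum $z\geq 1$, then $(1-r)^z\le\prod_c(1-rz_c)\le e^{-rz}$. Therefore
\begin{equation}\label{eq:int}
\int_0^1r^m\prod_c(1-rz_c)\,dr=(1+O(1/z))\,\frac{m!}{z^{m+1}}\qquad(m=0,1,2).
\end{equation}
Since $\psi_{ej}\ge\hX_j$, (G1) gives $\sum_cz_{ec}\ge\mu_e(t)/2$. Hence $g_{ei}\lesssim1/d$, and $\phi_{ei}=1-O(1/d)$. So $\psi_{ej}=(1+O(1/d))\hX_j$, and (G1) and \eqref{eq:int} give
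\[
h_{ei}=(1+O(\rho))\,q\hX_{i^e}/\mu_e(t).
\]
Summing over $e$ and using (G1) for $i$ gives the estimate for $\sum_eh_{ei}$. Integrating it gives the estimate for $\hX_i$, and substituting back gives the estimate for $h_{ei}$.

For fixed $e$, the numbers $z_{ec}$ are therefore equal up to factors $1+O(\rho)$. Differentiating \eqref{eq:dmp} and using \eqref{eq:int} gives the value of $\ell^e_{ij}$. The function $g_{ei}$ is multilinear in the $\psi_{ej}$. By \eqref{eq:int}, on the segment between the old and new arguments its mixed derivatives satisfy $\psi_{ej}\psi_{el}|\partial_j\partial_lg_{ei}|\lesssim\omega_{jl}\,g_{ei}(\psi)$. Taylor's theorem gives \eqref{eq:taylor}.
\end{proof}

\subsection{The linear response}

Let $K(t)$ be the matrix on live slots with $K_{ij}=\sum_{e:\,i,j\in I(e)}h_{ei}\ell^e_{ij}$. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:K}
|K_{ij}|\lesssim\alpha_i\,(w+w^2)(i,j),\qquad\sum_j|K_{ij}|\le3+O(\rho).
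\end{equation}
Let $h_f$ be the vector with entries $h_{fi}$ on $I(f)$ and $0$ elsewhere. We will approximate the relative change in $\hX$ caused by $\gamma$ by the solution, indexed by live slots, of
\[
\dot\xi^\gamma=-K\xi^\gamma+h_f,\qquad\xi^\gamma(s)=-\one_\gamma.
\]

\begin{lemma}\label{lem:linear}
For each live slot $i$, we have $|\xi_i^\gamma|\lesssim(1+T)^4(\one_\gamma(i)+\nu_i^\gamma)+\sm$.
\end{lemma}
\begin{proof}
\emph{Step 1: a contraction.} Let $H$ be the positive semidefinite matrix with
\[
\langle\by,H\by\rangle=\sum_{e=uv\text{ pending}}\operatorname{Var}_{c\in F(e)}\big(\by_{(u,c)}+\by_{(v,c)}\big),
\]
where $c$ is uniform. Explicitly, $(H\by)_i=\sum_{e\sim i}\lambda_e\big(\by_i+\by_{i^e}-\lambda_e\sum_{j\in I(e)}\by_j\big)$. Regard $\alpha$ and $\theta$ as diagonal matrices. Lemma~\ref{lem:basic} and \eqref{eq:rate} give
\[
K=\alpha(H+H')-\theta,\qquad\text{where }|H'|\lesssim\rho\,(\mathrm{Id}+w+w^2)\text{ entrywise}.
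\]
In operator norm, $\|H\|\lesssim1$ and $\|H'\|\lesssim\rho$. If $\dot\xi=-K\xi+\alpha\bo$ for some source $\bo$, then $\by=q\alpha^{-1}\xi$ satisfies
\begin{equation}\label{eq:y}
\dot\by=-(H+H')\alpha\by+q\bo .
\end{equation}
Put $|\by|_t^2=\langle\by,\alpha(t)\by\rangle$. Then $\|\alpha\by\|_2\le|\by|_t\le\|\by\|_2$, and so $\|\xi\|_2\le e^T|\by|_t$.

Consider the unperturbed equation $\dot\by=-H\alpha\by$. Along it, $|\by|_t$ is nonincreasing, because $H$ is positive semidefinite and $\alpha$ is nonincreasing. If $\by(r)=H^{1/2}\bg(r)$ at some time $r$, then $\by=H^{1/2}\bg$ afterwards, where $\dot\bg=-H^{1/2}\alpha\by$. Thus $\frac d{dt}\|\bg\|_2^2=-2|\by|_t^2$. Combining this with monotonicity gives
\begin{equation}\label{eq:decay}
|\by(t)|_t\lesssim\frac{\|\bg(r)\|_2}{\sqrt{1+t-r}} .
\end{equation}

\emph{Step 2: an $\ell^2$ bound.} We claim that for every vector $\bg$,
\begin{equation}\label{eq:dual}
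\sum_\gamma\lambda_\gamma\langle\bg,\xi^\gamma(t)\rangle^2\lesssim\frac{e^{2T}}{1+T}\,\|\bg\|_2^2.
\end{equation}
By duality, it suffices to show that $\xi=\sum_\gamma\lambda_\gamma\pi_\gamma\xi^\gamma$ has $\|\xi\|_2\lesssim e^T/\sqrt{1+T}$ whenever $\|\pi\|_\lambda\le1$. Let $\bar\pi_e$ be the mean of $\pi$ over the live triples of $e$, and put
\[
B_i=\sum_{e\sim i}\lambda_e\bar\pi_e,\qquad B_i^\circ=\sum_{\gamma\ni i}\lambda_\gamma(\pi_\gamma-\bar\pi_f).
\]
By Cauchy--Schwarz, $\|B\|_2\lesssim1$, even if $\bar\pi_e$ is replaced by $|\bar\pi_e|$. The inner product $\langle B^\circ,\by\rangle$ is a sum of covariances, one for each pending edge, so it is at most $\langle\by,H\by\rangle^{1/2}$. Hence $B^\circ$ is the image under $H^{1/2}$ of a vector of norm at most $1$.

Now \eqref{eq:y} holds with $\by(s)=-B-B^\circ$ and $\|\bo-B\|_2\lesssim\rho$. So $\tilde\by=\by+qB$ satisfies
\[
\tilde\by(s)=-B^\circ,\qquad\dot{\tilde\by}=-H\alpha\tilde\by+qH\alpha B+O\big(\rho|\tilde\by|_t+\rho q\big),
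\]
with the error measured in $\ell^2$. Duhamel's formula and \eqref{eq:decay} give
\[
|\tilde\by(t)|_t\lesssim\frac1{\sqrt{1+T}}+\int_s^t\Big(\frac{e^{-(r-s)}}{\sqrt{1+t-r}}+\rho(r)e^{-(r-s)}+\rho(r)|\tilde\by(r)|_r\Big)dr.
\]
As $\rho(r)=\rho(t)e^{-(t-r)}$, the first two integrands contribute $O((1+T)^{-1/2})$. Moreover $\int_s^t\rho(r)(1+r-s)^{-1/2}dr\lesssim\rho(t)(1+T)^{-1/2}$. Since $\rho(t)$ is at most a small constant, the third term can be absorbed, and $|\tilde\by(t)|_t\lesssim(1+T)^{-1/2}$. The same bound follows for $\by$, which proves \eqref{eq:dual}.

\emph{Step 3: smoothing.} Write $(\cK\xi)(t)=-\int_s^tK(r)\xi(r)\,dr$ and $\xi^0=-\one_\gamma+\int_s^th_f$. Then $\xi^\gamma=\xi^0+\cK\xi^\gamma$, so
\[
\xi^\gamma=\sum_{m=0}^3\cK^m\xi^0+\cK^4\xi^\gamma.
\]
We have $|\xi^0|\lesssim(1+T)(\one_\gamma+w\one_\gamma)$. So the sum obeys the bound in the lemma, by \eqref{eq:K} and (R2). It remains to show that $(\cK^4\xi^\gamma)_i$ is small.

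By \eqref{eq:rows}, every row of a product of two or four matrices $K(r)$ has norm $O(\sqrt{\kappa/D})$. With \eqref{eq:dual}, this gives
\[
\|(\cK^4\xi^\gamma)_i\|_\lambda\lesssim\sqrt{\kappa/D}\;e^T/\sqrt{1+T}=\sqrt{\kappa\sigma}.
\]
Next, $\cK^2\xi^\gamma$ starts at $0$ and solves $\dot\xi=-K\xi+\alpha\bo$ with $\alpha\bo=-K\cK\xi^0$. By \eqref{eq:rows} and \eqref{eq:K}, $\|\bo\|_2\lesssim(1+T)^2\sqrt{\kappa/D}$. So \eqref{eq:y} and Gr\"onwall's inequality give $\|\cK^2\xi^\gamma\|_2\lesssim e^T\sqrt{\kappa/D}$. Applying $\cK^2$ once more, we get $|(\cK^4\xi^\gamma)_i|\lesssim e^T\kappa/D\lesssim\beta/(1+T)$.
\end{proof}

\subsection{The true response}

The forecast after firing $\gamma$ can be computed on the same index set as before. Freeze $\phi^\gamma_{fi}=1-\one_\gamma(i)$ for $i\in I(f)$, and keep \eqref{eq:dmp} for all $e\ne f$. The zero factors remove the two slots of $\gamma$ from the equations for all other slots. Suppressing the superscript $\gamma$ on the left, define
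\[
a_{ei}=\frac{\phi_{ei}^\gamma}{\phi_{ei}}-1,\qquad\eta_i=\sum_{e\sim i}a_{ei},\qquad A_i=\sum_{e\sim i}|a_{ei}|,\qquad A_{ei}=A_i-|a_{ei}|,\qquad Q_i=\sum_{e\ne e'}|a_{ei}a_{e'i}|.
\]
For $e\ne f$, define $E_{ei}$ by
\[
g_{ei}^\gamma/g_{ei}-1=\sum_j\ell_{ij}^e(\eta_j-a_{ej})+E_{ei}.
\]
For $e=f$, use the same formula with left side $0$. Differentiating $a_{ei}$ gives, in both cases, the exact equation
\begin{equation}\label{eq:a}
\dot a_{ei}=h_{ei}\Big[\one[e=f]+a_{ei}-\sum_j\ell^e_{ij}(\eta_j-a_{ej})-E_{ei}\Big],\qquad a_{ei}(s)=-\one[e=f]\one_\gamma(i).
\end{equation}

Call the pair $(e,i)$ \emph{near} if $e=f$ or $i^e\in\gamma$, and \emph{far} otherwise. Near pairs are explicit. If $e=f$ and $i\in\gamma$, then $a_{ei}=-1$. Every other near pair has $\phi^\gamma_{ei}=1$, so $0\le a_{ei}\lesssim T\lambda_e$. Let
\[
Z_i=\sum_{e:\,(e,i)\text{ far}}|a_{ei}|,
\]
and let $w_e$ be $w$ with the triples of $e$ deleted. Then
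\begin{equation}\label{eq:near}
A_j\le\one_\gamma(j)+O(T\nu_j^\gamma)+Z_j,\qquad
A_{ej}\lesssim\one_\gamma(j)+T(w_e\one_\gamma)(j)+Z_j\ \ (e\ne f),\qquad A_{fj}=Z_j .
\end{equation}
The last identity, for $j\in I(f)$, holds because $G$ is simple.

\begin{lemma}\label{lem:far}
Each $Z_i$ is small. Consequently $A_i\le\one_\gamma(i)+\md$.
\end{lemma}
\begin{proof}
Put $\Omega=L^{1/20}$. The $Z_i$ are continuous in $t$ and vanish at $t=s$. So it suffices to assume that they satisfy the two bounds defining ``small'' with constant $\Omega$ throughout $[s,t]$, and to deduce these bounds with an absolute constant.

\emph{Step 1: the remainders.} By the assumption and \eqref{eq:near}, $A_j\le\one_\gamma(j)+\Omega\cdot\md$, and $\Omega\sigma=o(1)$. The relative change $\chi_{ej}=\prod_{e'\ne e}(1+a_{e'j})-1$ of $\psi_{ej}$ therefore satisfies
\[
|\chi_{ej}|\lesssim A_{ej},\qquad\chi_{ej}=\eta_j-a_{ej}+O(Q_j).
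\]
For $e\ne f$, at most one slot of $I(e)$ lies in $\gamma$. So \eqref{eq:taylor} applies, and together with \eqref{eq:a} it gives
\begin{equation}\label{eq:E}
|E_{ei}|\lesssim\sum_j\omega_jQ_j+\sum_{j\ne l}\omega_{jl}A_{ej}A_{el},\qquad
|a_{ei}|\lesssim\lambda_e\int_s^t\sum_j\omega_j|\chi_{ej}|\qquad(e\ne f).
\end{equation}
For $e=f$, we have $|E_{fi}|\lesssim\sum_j\omega_jZ_j$.

Let $P_{ei}=\one[e=f]+A_i+A_{i^e}+\lambda_e\sum_{j\in I(e)}A_j$. Then $\sum_j\omega_jP_{ej}\lesssim P_{ei}$, and by (R1) and (R2),
\[
\sum_{e\sim i}\lambda_eP_{ei}\lesssim\one_\gamma(i)+\Omega\cdot\md.
\]
We have $Q_j\lesssim\Omega\sigma A_j$. In each product $A_{ej}A_{el}$ in \eqref{eq:E}, one factor is $O(\Omega\sigma)$. Hence, for every $e\sim i$,
\[
|E_{ei}|+\sum_j\omega_jQ_j\lesssim\Omega\sigma P_{ei},\qquad|a_{ei}|\lesssim\one[e=f]\one_\gamma(i)+\frac1D\int_s^tP_{ei}.
\]
Summing these bounds and using $(1+T)/D\lesssim\sigma$ yields
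\begin{equation}\label{eq:rem}
\sum_{e\sim i}\lambda_e\Big(|E_{ei}|+|a_{ei}|+\sum_j\omega_j(|a_{ej}|+Q_j)\Big)\lesssim\Omega^2\sigma\,\big(\one_\gamma(i)+\md\big).
\end{equation}

\emph{Step 2: comparison with the linear response.} Summing \eqref{eq:a} over $e$ gives $\dot\eta=-K\eta+h_f+\cR$, where $|\cR_i|$ is bounded by \eqref{eq:rem}. The vector $\by=\eta-\xi^\gamma-\int_s^t\cR$ starts at $0$ and satisfies $\dot\by=-K\by-K\int_s^t\cR$. By (R2), each coordinate of the last term is at most $\Omega^2\sigma\cdot\md$. The row sum bound in \eqref{eq:K} and Gr\"onwall's inequality give
\[
\max_i\|\by_i\|_\infty\lesssim\Omega^2\!\int_s^te^{3(t-r)}\sigma(r)^2dr\lesssim\Omega^2\sigma^2,\qquad
\max_i\|\by_i\|_\lambda\lesssim\Omega^2\!\int_s^te^{3(t-r)}\sigma(r)^{3/2}dr\lesssim\Omega^2d^{-3/2}.
\]
By (R3), both $\by_i$ and $\Omega^2\sigma\cdot\md$ are small. So Lemma~\ref{lem:linear} gives, with absolute constants,
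\begin{equation}\label{eq:eta}
|\eta_j|\lesssim(1+T)^4(\one_\gamma(j)+\nu_j^\gamma)+\sm.
\end{equation}

\emph{Step 3: the far pairs.} First consider the triples $\gamma\not\ni i$. Sum the second bound in \eqref{eq:E} over the far pairs at $i$, using $|\chi_{ej}|\lesssim|\eta_j|+|a_{ej}|+Q_j$. By \eqref{eq:rem}, the last two terms contribute a small family. For the first we use \eqref{eq:eta}. The term $\one_\gamma(i^e)$ vanishes for far pairs. What remains is a small family plus at most a polynomial in $T$ times $((w^2+w^3)\one_\gamma)(i)$. By (R2), $Z_i\one[i\notin\gamma]$ is small.

Now let $\gamma\ni i$. Use \eqref{eq:E} with $|\chi_{ej}|\lesssim A_{ej}$ and \eqref{eq:near}. Every slot $j$ that occurs lies outside $\gamma$, so $Z_j\lesssim\beta/(1+T)$ by the previous paragraph. Since $w_e(i^e,i)=0$, the other terms contribute at most a constant times
\[
T^2\Big(\sum_{y\in\gamma\setminus\{i\}}w^2(i,y)+(w^3\one_\gamma)(i)\Big)\lesssim\frac{T^2\kappa}D\lesssim\frac\beta{1+T}.
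\]
So $Z_i\lesssim\beta/(1+T)$ for these triples. Their total rate is $O(1)$, so $Z_i\one[i\in\gamma]$ is small too.
\end{proof}

\begin{lemma}\label{lem:second}
For all $e\sim i$, we have $\sum_\gamma\lambda_\gamma Q_i\lesssim\beta$ and $\sum_\gamma\lambda_\gamma|E_{ei}|\lesssim\beta$.
\end{lemma}
\begin{proof}
The triples with $f=e$ have total rate $1$, and for them $|E_{ei}|\lesssim\beta$. By \eqref{eq:E}, it remains to bound $\sum_\gamma\lambda_\gamma Q_j$ and $\sum_{\gamma:f\ne e}\lambda_\gamma A_{ej}A_{el}$ for distinct $j,l\in I(e)$.

Split each factor into its near and far parts. Two far parts contribute $O(\beta)$, by Cauchy--Schwarz. A near part has $\lambda$-weighted sum $O(1+T)$, and a far part is uniformly $O(\beta/(1+T))$. So mixed products also contribute $O(\beta)$.

Two distinct pairs $(e',j)$ and $(e'',j)$ are both near only when $j^{e'}$ and $j^{e''}$ are the two slots of $\gamma$. Their contribution to $\sum_\gamma\lambda_\gamma Q_j$ is $O(T^2w^3(j,j))=O(\beta)$.

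Finally, $\sum_{\gamma:f\ne e}\lambda_\gamma\one_\gamma(x)\one_\gamma(y)\lesssim(\mathrm{Id}+w_e)(x,y)$. By \eqref{eq:near}, the near parts of $A_{ej}$ and $A_{el}$ therefore contribute at most a constant times $(1+T)^2(\mathrm{Id}+w_e)^3(j,l)$. We have $j\ne l$, and $w_e(j,l)=0$ because $G$ is simple. So this is $O((1+T)^2\kappa/D)=O(\beta)$.
\end{proof}

\subsection{The drift}

Put $\bar a_{ei}=\sum_\gamma\lambda_\gamma a_{ei}+h_{ei}$ and $\bar\eta_i=\sum_{e\sim i}\bar a_{ei}$. Since $\hX_i^\gamma/\hX_i-1=\eta_i+O(Q_i)$ and $\partial_s\hX_i=-\partial_t\hX_i=\hX_i\sum_eh_{ei}$, Lemma~\ref{lem:second} gives
\begin{equation}\label{eq:driftX}
\partial_s\hX_i+\sum_\gamma\lambda_\gamma(\hX_i^\gamma-\hX_i)=\hX_i\,(\bar\eta_i+O(\beta)).
\end{equation}

\begin{lemma}\label{lem:drift}
We have $\max_i|\bar\eta_i|\lesssim\sigma+\kappa e^T/d$. If $s\le s_*$, then $\max_i|\bar\eta_i|\lesssim\sigma+\kappa(\ln L)/d$.
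\end{lemma}
\begin{proof}
Let $a^*_{ei}=-h_{ei}$ and $\eta_i^*=\sum_ea^*_{ei}$. Differentiating $h_{ei}=qg_{ei}/\phi_{ei}$ gives
\[
\dot a^*_{ei}=h_{ei}\Big[1+a^*_{ei}-\sum_j\ell^e_{ij}(\eta^*_j-a^*_{ej})\Big],\qquad a^*_{ei}(s)=-\lambda_e.
\]
Apart from the terms $E_{ei}$, this is the $\lambda$-weighted sum of the equations \eqref{eq:a}, with the same initial value. Subtracting and using Lemma~\ref{lem:second}, we get
\[
\dot{\bar a}_{ei}=h_{ei}\Big[\bar a_{ei}-\sum_j\ell^e_{ij}(\bar\eta_j-\bar a_{ej})+O(\beta)\Big],\qquad\bar a_{ei}(s)=0.
\]
Thus $\dot{\bar\eta}=-K\bar\eta+O(\max|\bar a|+\beta)$ and $|\dot{\bar a}_{ei}|\lesssim(\max|\bar\eta|+\max|\bar a|+\beta)/D$. Let $\Psi=\max|\bar\eta|+\sqrt D\max|\bar a|$. By \eqref{eq:K} and $D^{-1/2}\le\rho$, its right derivative is at most $(3+O(\rho))\Psi+O(\beta)$. Hence
\[
\Psi(t)\lesssim\int_s^te^{3(t-r)}\beta(r)\,dr\lesssim\kappa e^T/d+\sigma.
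\]

Now suppose $s\le s_*$. We improve the growth rate from $3$ to $2$. Fix a vertex $v$. In both $\hX$ and $\hX^\gamma$, every pending edge has $\sum_cz_{ec}\ge d/4\ge25L$. So the products in \eqref{eq:row} are at most $n^{-25}$. Up to errors $O(n^{-24})$, equation \eqref{eq:row} then shows that firing $\gamma$ changes $\sum_c\hX_{(v,c)}$ by $-q\one[v\in f]$, and that $\partial_s\sum_c\hX_{(v,c)}$ is $q$ times the number of pending edges at $v$. Consequently the left side of \eqref{eq:driftX}, summed over the live slots at $v$, is $O(n^{-22})$. On these slots the $\hX_i$ are equal up to factors $1+O(\rho)$ and are at least $1/n$. Also $\beta\ge n^{-3}$. Therefore
\begin{equation}\label{eq:mean}
\text{the mean of $\bar\eta$ over the live slots at $v$ is }O(\beta+\rho\Psi).
\end{equation}

For distinct live slots $i,j$ at $v$, Lemma~\ref{lem:basic} gives $K_{ij}=-(1+O(\rho))\alpha_iw^2(i,j)$. By (G3), the numbers
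\[
\frac{\theta_v(s)+\eps^{1/11}}{|F(v)|}-w^2(i,j)\one[j\ne i]\qquad(j\text{ a live slot at }v)
\]
are nonnegative. Their sum is $\theta_v(s)+\eps^{1/11}-\sum_{e\sim i}\lambda_e(1-\lambda_e)=O(\eps^{1/11}+\rho)$. With \eqref{eq:mean}, this shows that the slots at $v$ contribute only $O(\beta+(\eps^{1/11}+\rho)\Psi)$ to $(K\bar\eta)_i$. The other entries of row $i$ have absolute sum at most $2+O(\rho)$. As $\eps^{1/11}t_1=o(1)$, we conclude that
\[
\Psi(t)\lesssim\int_s^te^{2(t-r)}\beta(r)\,dr\lesssim\kappa\ln(1+T)/d+\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
The load $U$ has one term $\hX_y\hX_{y'}/\mu_{\gamma'}(t)$ for each live triple $\gamma'=\{x,y,y'\}$. By Lemma~\ref{lem:basic}, this term is $O(\lambda_{\gamma'})$. Let $\chi_y=\hX_y^\gamma/\hX_y-1$. For an edge, $\chi_y=-\one_\gamma(y)$. For a slot, $|\chi_y|\lesssim A_y$. By \eqref{eq:near}, Lemma~\ref{lem:far} and (R2),
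\[
|U^\gamma-U|\lesssim\sum_yw(x,y)|\chi_y|\lesssim\nu_x^\gamma+\sigma\one_\gamma(x)+\sm.
\]
This proves (a).

For (b), the relative change of a term is $\chi_y+\chi_{y'}+\chi_y\chi_{y'}$. Since $|\chi_y|\lesssim\one_\gamma(y)+\md$, we have $\sum_\gamma\lambda_\gamma|\chi_y\chi_{y'}|\lesssim w(y,y')+\sigma\lesssim\sigma$. For an edge $y$, the linear part cancels exactly against $\partial_s\hX_y=\hX_y$. For a slot, apply \eqref{eq:driftX} and Lemma~\ref{lem:drift}.
\end{proof}

\section{Background on martingales}\label{sec:mart}

Our martingales are compensated sums of jumps. If the possible jumps at a given time have sizes $J_\gamma$ and rates $\lambda_\gamma$, then the \emph{variance} of the martingale (its predictable quadratic variation) accumulates at rate $\sum_\gamma\lambda_\gamma J_\gamma^2$. We use the continuous-time form of Freedman's inequality.

\begin{lemma}[\cite{Fre}]\label{lem:freedman}
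Let $M$ be such a martingale with $M(0)=0$. Suppose its jumps have absolute value at most $J$ and its total variance is at most $V$. Then for $a>0$,
\[
\Pr[\sup|M|\ge a]\le2\min\Big\{\exp\Big(-\frac{a^2}{2V+2Ja/3}\Big),\ \Big(\frac{eV}{aJ}\Big)^{a/J}\Big\}.
\]
\end{lemma}

As in discrete time, both bounds follow from the supermartingale $\exp(rM-V_t(e^{rJ}-1-rJ)/J^2)$, where $r>0$ and $V_t$ is the variance so far.

We often use the case where $a$ is constant and $J=O(1/L)$. Then $V=O(1/L)$ gives probability at most $n^{-c}$ for a constant $c>0$. If $VL$ is at most a sufficiently small constant, the probability is at most $n^{-20}$.

\section{Well-Behaved Colorings}\label{sec:well}

A run is \emph{well-behaved} if its state is good at every time $s\le t_1$. Let $\tau$ be the infimum of the times in $[0,t_1]$ at which (G1) fails, with $\tau=\infty$ if there are none.

\begin{lemma}\label{lem:codeg}
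For a suitable absolute constant $C_2$, with probability at least $1-n^{-20}$, conditions (G2) and (G3) hold at all times $s\le t_1$ with $s<\tau$.
\end{lemma}
\begin{proof}
Let $\mathcal F$ be a family of at most $k$ disjoint sets of at most three elements each, and put
\[
W(s)=\frac1k\sum_{B\in\mathcal F}\ \prod_{x\in B}\frac{X_x(s)}{p_x(s)} .
\]
Before $\tau$, each live element $x$ dies at rate $\theta_x+O(\rho)$, and two given elements die together at rate $O(1/d)$. So a set of at most $3m$ live elements loses a member at rate at least $\sum_x\theta_x-O(m\rho+m^2/d)$. For any such set,
\[
\mathbb E\Big[\one[s<\tau]\prod_x\frac{X_x(s)}{p_x(s)}\Big]\le\exp\big(O(m\rho(s)+m^2/D)\big).
\]
Each term of $W$ is at most $e^{3s}/k$. So the sum of the products of $m$ distinct terms, taken in all orders, is at least $(W-me^{3s}/k)_+^m$. By Markov's inequality, except with probability $n^{-30}$, either $s\ge\tau$ or
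\begin{equation}\label{eq:W}
W(s)\le W(0)\exp\big(O(\rho(s)+m/D+L/m)\big)+me^{3s}/k.
\end{equation}
Taking $m=\lceil L/\sqrt{1+s}\,\rceil$ gives $e^{-s}W(s)\lesssim\kappa$. For $s\le s_*$, taking $m=\lceil L\eps^{-1/10}\rceil$ gives $W(s)\le W(0)+O(\eps^{1/10})$.

We apply these bounds on a time grid of mesh $1/n$. They extend to all times, because $W(s')\le e^{3(s'-s)}W(s)$ for $s'\ge s$. We use the following $O(n^3)$ families, one for each pair $x,y$ of the indicated form.
\[
\begin{array}{lll}
x,\ y&\text{members of }\mathcal F&\text{contribution to }w^2(x,y)\text{, up to }1+O(\rho(s))\\[2pt]\hline
(v,c),\ (v,c')&\{uv,(u,c),(u,c')\}\text{, over }u&We^{-s}/(kp_v^2)\\
(v,c),\ (v',c)&\{uv,uv',(u,c)\}\text{, over }u&\text{at most }We^{-s}/(kp_vp_{v'})\\
uv,\ vv'&\{(u,c),(v,c),(v',c)\}\text{, over }c&W/(kp_v)
\end{array}
\]
Each entry of the last column is at most $We^{-s}/D$. For any distinct $x,y$, at most two further intermediate elements contribute to $w^2(x,y)$, and each contributes $O(D^{-2})$. This proves (G2).

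For $s\le s_*$, the first line has $W(0)=\deg(v)/k$ and accounts for all of $w^2(i,j)$. It gives $w^2(i,j)\le(\theta_v(s)+O(\eps^{1/10}))/(kp_v)$. The family of single slots at $v$ gives $|F(v)|\le(1+O(\eps^{1/10}))kp_v$. Together these prove (G3).
\end{proof}

Write $U_{x,t}(s)$ for the forecast load computed from the state at time $s$. Stop this process at time $t$, at the death of $x$, or when the state ceases to be good, whichever comes first. Let $M_{x,t}$ be the compensated sum of its jumps.

\begin{lemma}\label{lem:well}
Until it is stopped, $U_{x,t}(s)=\theta_x(t)+M_{x,t}(s)+O((\ln L)/d(t))$. The run is well-behaved with probability at least $1-n^{-10}$.
\end{lemma}
\begin{proof}
The forecast from time $0$ is symmetric in the colors. So \eqref{eq:row} first gives $\hX_{(v,c)}\ge p_v$. The products in \eqref{eq:row} are then at most $e^{-d}\le n^{-100}$, so $\hX_{(v,c)}=p_v+O(n^{-100})$. Hence $U_{x,t}(0)=\theta_x(t)+O(n^{-90})$.

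We integrate the drift bound of Proposition~\ref{prop:step}(b) over $s$. We have $\int_0^t\sigma\,ds=\ln(1+t)/d$ and $\int_0^t\kappa\,ds\lesssim1$. If $t>s_*$, then also
\[
\int_{s_*}^t\kappa e^T\,ds\lesssim e^{t-7s_*/4}+L/d\le\eps^{1/20}+1.
\]
So the total drift is $O((\ln L)/d)$, which proves the first assertion.

By Proposition~\ref{prop:step}(a), $M_{x,t}$ has jumps $O(1/d)$, and its variance up to time $s'$ is at most a constant times
\begin{equation}\label{eq:var}
\int_0^{s'}\Big(\frac1{d(s)}+\beta\Big)ds\lesssim\frac1d\Big(e^{-2(t-s')}+\int_0^t\frac{\kappa(s)}{1+t-s}\,ds+\frac{\ln L}{d^{2/3}}\Big)\lesssim\frac1d .
\end{equation}
These constants are absolute. So for $C_1$ large, Lemma~\ref{lem:freedman} gives $\sup|M_{x,t}|\le\rho(t)/4$ except with probability $n^{-20}$. Take a union bound over all $x$ and over a grid of times $t$ that has mesh $n^{-4}$ and contains $t_1$. Assume also the event of Lemma~\ref{lem:codeg}.

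Suppose $\tau\le t_1$. All states before $\tau$ are good, so at time $\tau$ we have $|U_{x,t}-\theta_x(t)|\le\rho(t)/3$ for all live $x$ and all grid times $t\ge\tau$. Since $|\partial_tU_{x,t}|\lesssim n^2$, (G1) holds at time $\tau$ with $\rho/2$ in place of $\rho$. By right-continuity this contradicts the definition of $\tau$. So $\tau=\infty$, and the run is well-behaved.
\end{proof}

\section{Main Lemma}\label{sec:main}

It remains to analyze the process after $t_1$. We choose three more constants, in this order: a large $T_2$, a small $\zeta>0$, and a large $T_0$. Put
\[
t_0=t_1-T_0,\qquad t_2=t_1+T_2.
\]
In this section, constants in $O(\cdot)$ may depend on $\delta$, $b$ and $T_2$. Constants in $O_*(\cdot)$ may also depend on $\zeta$ and $T_0$. The symbols $w$, $\nu$ and $\lambda$ now refer to the state at time $t_0$. Note that $\kappa=o(1)$ on $[t_0,t_1]$.

A pending edge is \emph{healthy} if $Y_e\ge\mu_e/2$. A live triple is healthy if its edge is. Let $R_x(t)$ be the total rate of the healthy triples containing $x$, and write $S_x(t)$ for the actual load. In a well-behaved run, every $x$ that is live at a time $t\in[t_1,t_2]$ has $R_x(t),S_x(t)=O(S_x(t_1))=O(1)$. On this interval we rescale the load:
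\[
\widetilde S_x(t)=e^{t-t_1}\frac{p_x(t)}{p_x(t_1)}\,S_x(t).
\]
The scaling factor is at least $1$. Each term of $\widetilde S_x$ is a constant times $X_yX_{y'}/(p_yp_{y'})$, and the ideal value of $\widetilde S_x$ is the constant $\theta_x(t_1)$.

\begin{definition}[Exceptional elements]
For $x$ live at $t_0$, define a martingale $\cM_x$ on $[t_0,t_2]$ as follows. Up to time $t_1$ it equals $M_{x,t_1}-M_{x,t_1}(t_0)$. If the run is well-behaved, then from $t_1$ until $x$ dies its increments are the compensated jumps of $\widetilde S_x$ caused by healthy triples. At all other times it is constant. We call $x$ \emph{exceptional} if $\sup|\cM_x|>\zeta$.
\end{definition}

We keep following the set $F(e)=F(u)\cap F(v)$ even after $e=uv$ has arrived.

\begin{lemma}[Main Lemma]\label{lem:main}
There is a constant $C_0$, independent of $\zeta$ and $T_0$, such that with probability at least $1-n^{-8}$ the run is well-behaved and the following hold.
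\begin{enumerate}
\item At every $t\in[t_1,t_2]$, each live element $x$ that is not exceptional has $|S_x-\theta_x|\le C_0\zeta$ and $|R_x-\theta_x|\le C_0\zeta$.
\item Let $e$ be pending at $t_1$. Of the colors in $F(e)$ at that time, only $o(\mu_e(t_2))$ have an exceptional slot in $I(e)$ or are removed from $F(e)$ by an unhealthy edge before $t_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: the noise before $t_0$.} Since $t_1\to\infty$, we have $\int_0^{t_1}\kappa(s)(1+t_1-s)^{-1}ds=o(1)$. By \eqref{eq:var}, the variance of $M_{x,t_1}$ up to $t_0$ is $O(e^{-2T_0}/L)+o(1/L)$. Its jumps are $O(1/L)$. For $T_0$ large, Lemma~\ref{lem:freedman} gives $|M_{x,t_1}(t_0)|\le\zeta$ except with probability $n^{-20}$. By Lemma~\ref{lem:well}, we may therefore assume that
\begin{equation}\label{eq:start}
|S_x(t_1)-\theta_x(t_1)|\le2\zeta+o(1)\quad\text{for all non-exceptional $x$ live at $t_1$}.
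\end{equation}

\emph{Step 2: exceptional elements are locally rare.} Condition on a history that is good up to $t_0$. Whenever a triple $\gamma$ contributes to $\cM_x$, its rate is $O_*(\lambda_\gamma)$. Its jump is $O_*(\nu_x^\gamma)$, plus, before $t_1$, the term $V^\gamma$ of Proposition~\ref{prop:step}. The terms $V^\gamma$ are $O(1/L)$ and have total variance $o(1/L)$. Moreover,
\begin{equation}\label{eq:orth}
\sum_\gamma\lambda_\gamma\nu_x^\gamma\nu_y^\gamma\lesssim(w^2+w^3)(x,y)=\begin{cases}O(1/L)&\text{if }x=y,\\ o(1/L)&\text{if }x\ne y.\end{cases}
\end{equation}
Take $m$ distinct elements, stop each of their martingales when its absolute value exceeds $\zeta$, and choose $m$ signs. The signed average has jumps $O_*(1/L)$ and variance $O_*(1/(mL))+o(1/L)$. So for a large constant $m$, Lemma~\ref{lem:freedman} gives
\[
\Pr[\text{$m$ given distinct elements are all exceptional}]\le2^mn^{-20}.
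\]

Consider nonnegative weights on the elements, determined at $t_0$, each $O(1/L)$ and with total $O(L^2)$. Suppose the exceptional elements have weight more than $L^{-1/2}$. Then the sum, over ordered $m$-tuples of distinct exceptional elements, of the products of their weights is at least $L^{-m}$. By Markov's inequality this has probability at most $O(L^3)^m\,n^{-20}\le n^{-19}$.

We deduce that, except with probability $n^{-15}$, every $x$ live at $t_0$ satisfies
\begin{equation}\label{eq:rare}
\sum_{y\text{ exceptional}}w(x,y)=o(1),\qquad\sum_{f\text{ exceptional edge}}\ \max_{y\in I(f)\cup\{f\}}w(x,y)=o(1),
\end{equation}
where $I(f)$ is taken at $t_0$. The first bound is immediate. For the second, an edge $f$ with $\mu_f(t_0)>L^2$ has $(w^2+w^3)(f,f)=o(1/L)$. It is thus exceptional with probability at most $n^{-20}$, and we may ignore such edges. By \eqref{eq:rate}, each slot lies in $I(f)$ for only $O(L^2)$ of the other edges. So their weights in the second sum total $O(L^2)$, as required.

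\emph{Step 3: the other elements stay on track.} Let $\Psi(t)$ be the maximum of $|S_x(t)-\theta_x(t)|$ over live non-exceptional $x$. We argue up to the first time that $\Psi>1/2$. Until then, every unhealthy edge is exceptional. The arrival of $f$ kills only $f$ and at most two slots of $I(f)$. So by \eqref{eq:rare}, all arrivals of unhealthy edges together change $\widetilde S_x$ by $o(1)$.

A non-exceptional pending edge has $R_e=1$ and $Y_e=(1+O(\Psi))\mu_e$. By \eqref{eq:rare}, every live non-exceptional $x$ therefore has
\[
R_x=\theta_x+O(\Psi)+o(1).
\]
Counting only healthy triples, a term $X_yX_{y'}/(p_yp_{y'})$ of $\widetilde S_x$ has relative drift $\theta_y+\theta_{y'}-R_y-R_{y'}+O(1/L)$. The terms with an exceptional element have total size $o(1)$. So the drift of $\widetilde S_x$ is $O(\Psi)+o(1)$. For non-exceptional $x$, the martingale part is at most $2\zeta$ in absolute value. With \eqref{eq:start}, we obtain
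\[
\Psi(t)\le4\zeta+o(1)+O\Big(\int_{t_1}^t\Psi\Big).
\]
By Gr\"onwall's inequality $\Psi=O(\zeta)$. For small $\zeta$, it therefore never reaches $1/2$ on $[t_1,t_2]$. This proves (a). Part (b) follows from \eqref{eq:rare} with $x=e$, because $w(e,i)=\lambda_e$ for $i\in I(e)$ and $1/\lambda_e=O_*(\mu_e(t_2))$.
\end{proof}

\subsection{Success above the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
At all times, $\mu_e\ge(k-\Delta)^2/k\ge(1+2\delta)\Lambda$. A well-behaved run has no failure before $t_1$.

\emph{From $t_1$ to $t_2$.} Condition on a well-behaved history up to $t_1$, and let $e=uv$ be pending. Say that a color of $F(e)$ is \emph{tracked} until it is removed by an unhealthy edge, or one of its two slots $i$ has $R_i>\theta_i+C_0\zeta$. Healthy triples remove tracked colors one at a time, each at rate at most $\theta_u+\theta_v+2C_0\zeta$. So the number of colors not removed in this way by time $t_2$ stochastically dominates a binomial variable with mean
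\[
Y_e(t_1)\exp\Big(-\int_{t_1}^{t_2}(\theta_u+\theta_v+2C_0\zeta)\Big)\ge(1-\rho(t_1)-O(\zeta))\,\mu_e(t_2)\ge(1-\delta/8)\,\mu_e(t_2).
\]
By the Chernoff bound, there is $c_1>0$, depending only on $\delta$, such that this number is below $2c_1\mu_e(t_2)$ with probability at most
\[
e^{-(1-\delta/4)\mu_e(t_2)}\le e^{-(1+5\delta/4)\Lambda}.
\]
The expected number of edges pending at $t_1$ is at most $n\Delta e^{-t_1}\le\sqrt{bL}\,e^\Lambda$. On the event of Lemma~\ref{lem:main}, only $o(\mu_e(t_2))$ colors cease to be tracked. So with probability $1-o(n^{-\delta})$,
\begin{equation}\label{eq:left}
Y_e(t_2)\ge c_1\mu_e(t_2)\ge c_1L\quad\text{for every $e$ pending at $t_1$}.
\end{equation}
Since $Y_e$ is nonincreasing, there is then no failure before $t_2$.

\emph{After $t_2$.} Condition on a history satisfying \eqref{eq:left} and Lemma~\ref{lem:main}, and on the order of the remaining edges. In this paragraph $F$, $Y$, $I$, $\mu$ and $S$ denote values at $t_2$. Stop as soon as some pending edge $e$ has lost more than $Y_e/2$ colors. Until then, a pending edge $f$ adjacent to $e$ removes a color of $e$ with conditional probability at most $2|F(e)\cap F(f)|/(c_1\mu_f)$. We have $\theta_v(t_2)\le\Delta e^{-t_2}/(k-\Delta)\le\sqrt b\,e^{-T_2}$. So by Lemma~\ref{lem:main}, these probability bounds sum to at most
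\[
\frac2{c_1}\sum_{i\in I(e)}S_i\le\zeta'Y_e,\qquad\text{where }\zeta'=\frac4{c_1}\big(\sqrt b\,e^{-T_2}+2C_0\zeta\big).
\]
Choose $T_2$, and then $\zeta$, so that $(6\zeta')^{c_1/2}\le e^{-5}$. By the Chernoff bound, a given edge $e$ causes the stop with probability at most $(6\zeta')^{Y_e/2}\le n^{-5}$. A union bound over the edges completes the proof.
\end{proof}

\subsection{Failure below the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Since $G$ is regular, all slots have the same $\theta(t)$ and all edges have the same $\mu(t)$. As $\sqrt{\mu(t_2)}\le(1-\delta)\sqrt\Lambda+e^{-T_2}\sqrt{bL}$, we can choose $T_2$ so that $\mu(t_2)\le(1-\delta)\Lambda$. On $[t_1,t_2]$, $\theta$ is bounded below by a positive constant. So $\vartheta(t)=2\theta(t)-3C_0\zeta$ is positive for small $\zeta$. Since $\mu(t_0)=O_*(L)$, in a good state at $t_0$ every element lies in $O_*(L)$ live triples. Below, $c'$ denotes a positive constant that may decrease from line to line.

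\emph{A separated family of edges.} With probability $1-n^{-c'}$, the run is well-behaved and at least $2e^\Lambda$ edges are pending at $t_1$. By \eqref{eq:orth} and Lemma~\ref{lem:freedman}, given the history up to $t_0$, each slot $i$ has $\sup_{[t_0,t_1]}|\cM_i|>\zeta/2$ with probability at most $n^{-c'}$. Discard each edge $e$ that has such a slot in $I(e)$. The expected number of discarded edges is $O_*(e^\Lambda L^{3/2}n^{-c'})$. So with probability $1-n^{-c'}$, at least $e^\Lambda$ edges remain.

Condition on such a history up to $t_1$, and let $I(e)$ refer to time $t_1$. Greedily choose a set $\cE$ of at least $e^\Lambda/L^4$ remaining edges such that no live triple meets $I(e)$ for two different $e\in\cE$. This is possible because each choice excludes $O_*(L^3)$ edges.

\emph{Independent clocks.} For $e\in\cE$ and $c\in F(e)$, let $\mathcal G_{ec}$ be the current set of healthy triples that contain a slot of $I(e)$ of color $c$ but do not contain $e$. These sets are disjoint, and they contain no triple of an edge of $\cE$.

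We construct the process on $[t_1,t_2]$ as follows. Each $e\in\cE$ has its own arrival clock, and one Poisson clock of rate $\vartheta(t)$ for each color in $F(e)$ at $t_1$. All these clocks are independent. Suppose the clock of $(e,c)$ rings while $c\in F(e)$ and $\mathcal G_{ec}$ has total rate at least $\vartheta$. Then we fire a member of $\mathcal G_{ec}$, chosen in proportion to its rate. All remaining rates are supplied by independent randomness. This gives the process its correct law.

Call $e\in\cE$ \emph{marked} if all its color clocks ring during $[t_1,t_2]$ and $e$ does not arrive. Different edges are marked independently. A color clock stays silent with probability $(1+O(\zeta))\mu(t_2)/\mu(t_1)\le2/b$, and $Y_e(t_1)\le(1+\rho(t_1))\mu(t_1)$. So for $b$ large and $\zeta$ small,
\[
\Pr[e\text{ is marked}]\ge e^{-T_2}e^{-(1+\delta/4)\mu(t_2)}\ge e^{-T_2}e^{-(1-3\delta/4)\Lambda}.
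\]
The expected number of marked edges is thus at least $n^{\delta/2}$. With probability $1-n^{-c'}$, their number is at least half its expectation.

Suppose that the event of Lemma~\ref{lem:main} holds, that $e$ is marked, and that no slot of $I(e)$ is exceptional. While $c\in F(e)$, the total rate of $\mathcal G_{ec}$ is at least $2\theta-2C_0\zeta-O(1/L)\ge\vartheta$. So every color of $e$ is removed by time $t_2$, and $\cA$ fails on $e$. It remains to show that most marked edges have no exceptional slot.

\emph{Marking rarely creates exceptional slots.} Fix $e\in\cE$ and $i\in I(e)$. Split the increments of $\cM_i$ after $t_1$ into the compensated jumps $\cM'$ driven by the clocks of $e$, and the rest $\cM''$. Conditioned on the clocks of $e$, the process $\cM''$ is still a martingale, with jumps and variance $O_*(1/L)$. Hence
\[
\Pr\big[\sup|\cM''|>\zeta/4\ \big|\ e\text{ is marked}\big]\le n^{-c'}.
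\]
Every triple fired by a clock of $e$ meets $I(e)$. So the variance of $\cM'$ is at most
\[
O_*(1/L)\sum_{j\in I(e)}\sum_{\gamma\ni j}\lambda_\gamma\nu_i^\gamma=O_*(1/L)\sum_{j\in I(e)}(w+w^2)(i,j)=o(1/L).
\]
Indeed, the terms $j=i$ and $j=i^e$ are $O(1/L)$, and each of the other $O(L)$ terms is $o(1/L)$ by (G2). Thus $\Pr[\sup|\cM'|>\zeta/4]\le n^{-20}$, with no conditioning on the clocks. Summing over $i$, we get
\[
\Pr[e\text{ is marked and $I(e)$ has an exceptional slot}]\le O(L)\big(n^{-c'}\Pr[e\text{ is marked}]+n^{-20}\big).
\]
By Markov's inequality, with probability $1-n^{-c'}$ the number of such edges is less than half the expected number of marked edges. Some marked edge then has no exceptional slot, and $\cA$ fails.
\end{proof}

\section{Further Work}\label{sec:further}

Theorem~\ref{thm:main} determines the critical surplus up to a factor $1+o(1)$. It would be interesting to find the width of the critical window, and to decide whether the number of uncolored edges is asymptotically Poisson inside it.

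We also leave open the range $\Delta=\Theta(\log n)$. There the endpoints of an edge can have noticeably different degrees at a given time, and our description of the process by a single ideal trajectory no longer applies.

\end{document}
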